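\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\A}{{\mathcal A}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lema}{Lemma}[section]
\newtheorem{cor}[lema]{Corollary}
\newtheorem{teo}{Theorem}
\renewcommand{\theteo}{\Alph{teo}}
\newtheorem*{prep}{Preparation Theorem}

\begin{document}

\title{On the Lyapunov instability detected by a finite jet of the potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an equilibrium of a mechanical system, with any number of degrees of freedom, is unstable whenever the $k$--jet of its $C^k$ potential excludes a local minimum. This is the finite order form of Lyapunov's conjecture. It follows that the converse of the Lagrange--Dirichlet Theorem holds for every smooth potential up to a flat function. The instability persists under arbitrary forces that are small at the critical order, and we compute the cohomology of the set of fast asymptotic motions.
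\end{abstract}

\section{Introduction}

According to the Lagrange--Dirichlet Theorem \cite{Lag}, \cite{Di}, a mechanical system is stable at a strict local minimum of its potential energy. We consider the Lagrange equations
\begin{equation}\label{EL}
\frac{d}{dt}\frac{\partial T}{\partial \dot x}-\frac{\partial T}{\partial x}=-\nabla U(x),\qquad T=\tfrac12\langle a(x)\dot x,\dot x\rangle,
\end{equation}
near the origin of $\R^n$. The potential $U$ and the positive definite symmetric matrix $a$ are of class $C^2$, with $U(0)=0$ and $\nabla U(0)=0$. After a linear change of coordinates, $a(0)$ is the identity.

For smooth potentials the converse fails. Painlev\'e's potential $\exp(-1/|x|)\sin(1/|x|)$ has no minimum at the origin, but surrounds it with barriers that confine the motions of small energy. There are also stable examples without barriers \cite{La}, and examples whose stability depends on the kinetic energy \cite{BB}. Painlev\'e's potential is \emph{flat}, that is, its Taylor series vanishes. Are flat terms the only reason for the failure?

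One way to exclude them is to assume analyticity, as in \cite{Ly} and in Arnold's problem 1971-4 \cite{Ar}. Palamodov \cite{Pa2} outlined a proof of instability at every critical point that is not a minimum; see \cite{Bu1}, \cite{Bu2} for later discussions. Burgos, Maderna and Paternain \cite{BMP} treated a class of non strict minima attained on hypersurfaces. The analytic problem has recently been settled. For the Euclidean kinetic energy, Yuan \cite{Yu} constructed an asymptotic motion at every critical point that is not a minimum, starting from a formal solution to all orders. Beretti, Jentzen and Kuckuck \cite{BJK} proved the full converse for smooth kinetic energies and potentials locally definable in a polynomially bounded o-minimal structure.

The other way is to keep the potential merely differentiable and to require that the absence of a minimum be visible at finite order. This leads to the following conjecture, attributed to Lyapunov in \cite{AG}:
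\begin{quote}
If the Taylor polynomial $P$ of order $k$ of the potential shows that the origin is not a local minimum, then the equilibrium is unstable.
\end{quote}
Following Barone-Netto \cite{Ba}, the assumption means that no function $P+o(|x|^k)$ has a local minimum at the origin. Equivalently, $\liminf_{x\to0}P(x)/|x|^k<0$.

The case $k=2$ is due to Lyapunov. The case in which the first nonzero jet takes negative values was treated in \cite{KP}, \cite{Ko}, \cite{MN}, \cite{Ta}. Garcia and Tal \cite{GT} proved the conjecture for two degrees of freedom, and Freire, Garcia and Tal \cite{FGT} proved it when the kernel of the Hessian has dimension at most two. Alva and Garcia \cite{AG} proved it under conditions on the lower jets and on the radial derivative. The theorems for analytic and definable potentials give the instability for $P$, but in general no change of coordinates removes the remainder $U-P$.

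In this paper we prove the conjecture for any number of degrees of freedom.

\bigskip
\noindent\textbf{Hypothesis.}
{\it There are an integer $k\ge2$ and a polynomial $P$ with $P(0)=0$ such that
$$\nabla U(x)=\nabla P(x)+o(|x|^{k-1}),\qquad \liminf_{x\to0}\frac{P(x)}{|x|^k}<0.$$}

The first condition is automatic if $U$ is $C^k$ and $P$ is its Taylor polynomial. For less regular potentials it is stronger than the bare expansion $U=P+o(|x|^k)$, which we do not treat. The minimum of $P$ on spheres is a semialgebraic function of the radius, hence
\begin{equation}\label{depth}
\min_{|x|=r}P(x)=-Mr^\alpha+o(r^\alpha)
\end{equation}
for some $M>0$ and some rational $\alpha$ with $2\le\alpha\le k$. We call a nonconstant motion \emph{asymptotic} if $(x,\dot x)\to(0,0)$ as $t\to-\infty$.

\begin{teo}\label{A}
Under the Hypothesis, the origin is Lyapunov unstable. Moreover, there is an asymptotic motion such that
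\begin{equation}\label{rate}
|x|^{-\alpha/2}\,\frac{d|x|}{dt}\longrightarrow\sqrt{2M}\qquad\text{as }t\to-\infty.
\end{equation}
\end{teo}

This is the largest speed allowed by the conservation of energy. As a consequence, a jet decides the stability exactly when it decides whether there is a minimum.

\begin{cor}\label{jets}
Let $k\ge2$, let $P=O(|x|^2)$ be a polynomial of degree at most $k$ and put $\mu=\liminf_{x\to0}P(x)/|x|^k$. Fix any kinetic energy and consider the $C^k$ potentials with $k$--jet $P$. If $\mu>0$ they are all stable, if $\mu<0$ they are all unstable, and if $\mu=0$ both behaviors occur.
\end{cor}

We also obtain the answer to the question above.

\begin{cor}\label{flat}
If $U$ is $C^\infty$ and the origin is Lyapunov stable, then there is a flat $C^\infty$ function $U_0$ such that $U+U_0$ has a strict local minimum at the origin.
\end{cor}

The proof does not use that the remainder is a potential force. Consider the equation
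\begin{equation}\label{forced}
\frac{d}{dt}\frac{\partial T}{\partial \dot x}-\frac{\partial T}{\partial x}=-\nabla P(x)+Q(t,x,\dot x),
\end{equation}
where $Q$ is continuous and locally Lipschitz in $(x,\dot x)$, and define
$$\Vert Q\Vert=\limsup_{x\to0}\ \sup\left\{\,|x|^{1-\alpha}\,|Q(t,x,v)|\ :\ t\in\R,\ |v|\le2\sqrt M\,|x|^{\alpha/2}\right\}.$$

\begin{teo}\label{B}
Let $P=O(|x|^2)$ be a $C^2$ semialgebraic function on $\R^n$ satisfying \eqref{depth} with $M>0$. There is $\eta>0$, depending only on $P$, such that if $\Vert Q\Vert\le\eta$ then the origin is Lyapunov unstable for \eqref{forced} and there is an asymptotic motion. If $\Vert Q\Vert=0$, this motion can be chosen to satisfy \eqref{rate}.
\end{teo}

The order $\alpha-1$ is optimal, for the force $-\nabla(2M|x|^\alpha)$ stabilizes the origin. Theorem \ref{B} includes every gyroscopic or dissipative force $B(t,x)\dot x$ with $B=o(|x|^{\alpha/2-1})$ uniformly in $t$. For earlier criteria with gyroscopic forces see \cite{BN}, \cite{Bu2}.

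Our last result describes the set of all the asymptotic motions whose radial speed is of order $|x|^{\alpha/2}$. We identify a trajectory with its state at the first crossing of a fixed small sphere $|x|=r_0$.

\begin{teo}\label{C}
Assume the Hypothesis. For all but finitely many $c$ in $(0,M)$, the asymptotic trajectories of \eqref{EL} with
$$\liminf_{t\to-\infty}\ |x|^{-\alpha/2}\,\frac{d|x|}{dt}>\sqrt{2c}$$
form a compact space $\A_c$. For small $r>0$, its \v Cech cohomology is
$$\check H^*(\A_c)\cong H^*\left(\{\,x: |x|=r,\ P(x)\le-c\,r^\alpha\}\right).$$
\end{teo}

For $\alpha=2$ these spaces are the spheres that parametrize the trajectories in the strong unstable manifolds. In general, a nonzero cohomology class of degree $j$ on the right forces a family of asymptotic trajectories of dimension at least $j$. A related formula for analytic gradient flows is due to Nowel and Szafraniec \cite{NS}. As far as we know, Theorems \ref{B} and \ref{C} are new even for polynomial potentials.

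As an example, let $r^2=x^2+y^2+z^2$ and
$$U(x,y,z)=\left(yz+x^2y-x^3\right)^2-x^8+\exp(-1/r)\sin(1/r).$$
The Hessian vanishes and the first nonzero jet is $y^2z^2\ge0$. There are infinitely many critical values along the $y$ axis, so $U$ is not definable in an o-minimal structure in any coordinates. The curve $y=x^{3/2}$, $z=x^{3/2}-x^2$ shows that $\alpha=8$ and $M=1$. Hence the origin is unstable, and there is an asymptotic motion with $r\sim(18t^2)^{-1/6}$.

The use of a Chetaev function $\langle V(x),\dot x\rangle$, where the vector field $V$ plays the role that the Euler field plays for a homogeneous potential, goes back to Palamodov \cite{Pa1}, \cite{Pa2}. We normalize this function as in McGehee's blow-up \cite{Mc}. Our main step is the construction, for an arbitrary $P$, of a field that has asymptotically the same constants as the Euler field. A second field makes the differential inequality strict, and this absorbs the remainder. The latter is a Lipschitz trivializing field of the kind introduced by Mostowski \cite{Mo} and Parusi\'nski \cite{Par}, and our induction on the dimension is inspired by their stratifications. The way we combine normal dilations at different scales is reminiscent of Graf's vector field \cite{Gr}.

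\section{Proof of the existence of the vector fields}

\emph{Subanalytic} will mean globally subanalytic; semialgebraic sets and functions are of this kind. We use analytic cell decomposition and the inequality $\dim(\overline X\setminus X)<\dim X$, see \cite{DM}. We also use the following theorem of Parusi\'nski \cite{Par} and Lion and Rolin \cite{LR}; see \cite[Section 2]{CM} for the version with several functions.

\begin{prep}
Given finitely many subanalytic functions and subsets of $\R^m\times\R$, there is a finite partition into subanalytic cells, compatible with the subsets, with the following properties. Each cell lies over an analytic submanifold $B$ of $\R^m$, and is either the graph of an analytic function on $B$ or a band between two such graphs, possibly at infinity. For each band there is a function $\theta$ on $B$ whose graph does not meet it, such that each given function either vanishes identically on the band or has the form
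\begin{equation}\label{prepared}
h=\mu_0\,\Phi(\mu_1,\dots,\mu_N),\qquad \mu_i(x,t)=b_i(x)\,|t-\theta(x)|^{q_i}.
\end{equation}
Here the $q_i$ are rational, $\theta$ and the $b_i$ are analytic and subanalytic, the $b_i$ have no zeros, the map $(\mu_1,\dots,\mu_N)$ is bounded, and $\Phi$ is analytic and has no zeros on a neighborhood of the closure of its image.
\end{prep}

Put $L(s)=\log(1/s)$ and $\varphi(t)=t\,L(|t|)$, with $\varphi(0)=0$. Along a Puiseux arc with parameter $t$, the derivation $tL(t)\,d/dt$ sends every subanalytic function $h$ to $\varphi(h)+O(|h|)$. We look for vector fields with the same property. A parameter $\lambda\in\{0,1\}$ allows us to treat at the same time the fields that send $h$ to $O(|h|)$.

A \emph{test family} $\F$ on $\R^m$ is a finite partition into subanalytic analytic submanifolds, called pieces, together with finitely many analytic subanalytic functions on each piece. Given $\lambda$, a vector $v$ at a point $x$ is \emph{$\F$--admissible} with constant $A$ if $|x|,|v|\le A$, if $v$ is tangent to the piece containing $x$, and if
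\begin{equation}\label{adm}
|dh(x)v-\lambda\varphi(h(x))|\le A\,|h(x)|
\end{equation}
for every function $h$ of that piece. Two test families have a common refinement, obtained by refining both partitions and restricting the functions. A vector that is admissible for the refinement is admissible for both.

In this section, the constants $C$ and those implicit in $O(\cdot)$ depend only on the fixed sets, functions and families and on $A$. They never depend on the points, the vectors or the radii. When we say that a vector we have constructed is admissible, we mean with a constant of this kind. The families we construct do not depend on $A$ or $\lambda$.

\begin{lema}\label{lift}
For every test family $\F'$ on $\R^{m+1}$ there is a test family $\F$ on $\R^m$ with the following property. If $v$ is $\F$--admissible at $x$ with constant $A$ and $|t|\le A$, then there is $v'\in\R$ such that $(v,v')$ is $\F'$--admissible at $(x,t)$.
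\end{lema}
\begin{proof}
Apply the Preparation Theorem to the pieces of $\F'$, to its functions extended by zero, and to the coordinate $t$. Take a partition of $\R^m$ compatible with the bases of the cells. As functions take all the $b_i$ and, for each graph $t=\xi(x)$, the functions $h(x,\xi(x))$. This defines $\F$.

If $(x,t)$ lies on a graph, then $v'=d\xi(x)v$ works. If it lies in a band, put
$$v'=d\theta(x)v+\lambda\varphi(t-\theta(x)).$$
The vector $(v,v')$ is tangent to the band, and the derivative of $\log|t-\theta|$ along it is $\lambda L(|t-\theta|)$. By \eqref{adm} for $b_i$, the derivative of $\log|\mu_i|$ is $\lambda L(|\mu_i|)+O(1)$. In particular, the bounded functions $\mu_1,\dots,\mu_N$ have bounded derivatives. Hence $\log|\Phi(\mu_1,\dots,\mu_N)|$ and its derivative are bounded. Therefore the derivative of $\log|h|$ is $\lambda L(|h|)+O(1)$, which is \eqref{adm}. The case $h=t$ shows that $v'$ is bounded.
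\end{proof}

\begin{cor}\label{two}
For every test family $\F$ on $\R^m$ there is a test family $\F^*$ on $\R^m$ with the following property. If $v$ is $\F^*$--admissible at $x$ with constant $A$, $0<s\le1$ and $|y-x|\le As$, then there is an $\F$--admissible vector at $y$ of the form
$$v+\lambda L(s)(y-x)+O(s).$$
\end{cor}
\begin{proof}
On $\R^m\times\R^m$ take the pieces $\R^m\times S$, where $S$ is a piece of $\F$, with the functions $h(y)$ of $\F$ and the functions $y_i-x_i$. Applying Lemma \ref{lift} $m$ times, we get $\F^*$ and an $\F$--admissible vector $v'$ at $y$ with $v'_i-v_i=\lambda\varphi(y_i-x_i)+O(s)$. Finally, $\varphi(t)-L(s)t=s\,\varphi(t/s)=O(s)$ for $|t|\le As$.
\end{proof}

For a closed set $X$ we write $d_X=\min\{1,\dist(\cdot,X)\}$, with $d_\emptyset=1$. The empty set has negative dimension.

\begin{lema}\label{grad}
For every subanalytic function $h$ on $\R^j$ there is a closed subanalytic set $Z$ of dimension less than $j$, outside of which $h$ is analytic and $d_Z\,|\nabla h|\le C|h|$.
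\end{lema}
\begin{proof}
The case $j=0$ is trivial. Otherwise prepare $h$ with respect to one variable $t$. On an open band, \eqref{prepared} gives $|t-\theta|\,|\partial_th|\le C|h|$. Put in $Z$ the closures of the cells that are not open and of the graphs of the functions $\theta$. Then $d_Z\le|t-\theta|$. Repeat this for each variable.
\end{proof}

Now fix a $C^2$ subanalytic function $g$ on $\R^m$. Given $\lambda$, a vector $v$ at $x$ and numbers $0<\tau\le s\le1$, an \emph{extension} of $v$ is a smooth vector field $W$ on the open ball $B(x,s)$ such that, for every $z$ in the ball and every $\xi\in\R^m$,
\begin{gather}
|W(z)-v-\lambda L(s)(z-x)|\le Cs,\label{Wa}\\
\langle DW(z)\xi,\xi\rangle\ge(\lambda L(s)-C)|\xi|^2,\qquad |DW(z)|\le C(1+\lambda L(\tau)),\label{Wb}\\
|dg(z)W(z)-\lambda\varphi(g(z))|\le C\left(|g(z)|+\sqrt\tau\right).\label{Wc}
\end{gather}
We call a closed subanalytic set $X$ \emph{good} if there are a test family $\F$ and $\gamma\in(0,1)$ such that, for both values of $\lambda$, every $\F$--admissible vector at any point $x$ has an extension whenever
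$$0<\tau\le1,\qquad\tau\le s\le\max\{\tau,\gamma\,d_X(x)\}.$$
According to our convention, $C$ may depend on the admissibility constant but not otherwise on $x,v,s,\tau$. Our aim is to show that the empty set is good.

\begin{lema}\label{base}
The whole space $\R^m$ is good.
\end{lema}
\begin{proof}
Here $s=\tau$. Take a test family containing the restrictions of $g$ and put $W(z)=v+\lambda L(\tau)(z-x)$. Then \eqref{Wa} and \eqref{Wb} are clear. Because $g$ is $C^2$,
$$dg(z)W(z)=dg(x)v+O(\tau+\tau L(\tau))=\lambda\varphi(g(x))+O(|g(x)|+\sqrt\tau).$$
This gives \eqref{Wc}, since $g(z)-g(x)=O(\tau)$ and $\varphi$ is H\"older continuous with exponent $1/2$ on bounded sets.
\end{proof}

A \emph{sheet} of dimension $j$ is, up to a permutation of the coordinates, the graph of an analytic subanalytic map $\psi:\Omega\to\R^{m-j}$ with bounded differential, where $\Omega\subset\R^j$ is open. The next lemma is the main step.

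\begin{lema}\label{remove}
Let $X$ be a closed subanalytic set and $\Gamma$ a sheet of dimension $j$. If $X\cup\overline\Gamma$ is good, then $X\cup Z$ is good for some closed subanalytic set $Z$ of dimension less than $j$.
\end{lema}
\begin{proof}
\emph{Step 1: the new family and the set $Z$.} Let $\F$ and $\gamma$ be given by the goodness of $X\cup\overline\Gamma$, and write $q(u)=(u,\psi(u))$. Let $\F_1$ be a refinement of $\F^*$ such that $\Gamma$ is a union of pieces, and whose functions on these pieces include the first partial derivatives of the components of $\psi$. Let $\F_2$ be a common refinement of $\F$ and $\F_1^*$.

By Lemma \ref{grad}, there is a closed subanalytic set $Z_0\subset\R^j$ of dimension less than $j$, containing $\partial\Omega$, such that $q$ maps each component of $\Omega\setminus Z_0$ into a single piece of $\F_1$ and
\begin{equation}\label{tangential}
d_{Z_0}\,|\nabla(h\circ q)|\le C\,|h\circ q|
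\end{equation}
there, for every function $h$ of that piece. Put $Z=\overline\Gamma\cap(Z_0\times\R^{m-j})$. This closed set is the union of $\overline\Gamma\setminus\Gamma$ and $q(\Omega\cap Z_0)$, so its dimension is less than $j$. Let $K_0=1+\sup|D\psi|$. Following $q$ along the segment from $u\in\Omega$ to a nearest point of $Z_0$, we see that
\begin{equation}\label{distances}
d_Z(q(u))\le K_0\,d_{Z_0}(u).
\end{equation}

We claim that $X\cup Z$ is good, with the family $\F_2$ and the constant $\gamma'=\gamma/(10K_0)$. Let $v$ be $\F_2$--admissible at $x$, let $\tau\le s\le\max\{\tau,\gamma'd_{X\cup Z}(x)\}$ and put $K=1/\gamma$. If $s=\tau$ or $\dist(x,\Gamma)\ge Ks$, then the extension exists by assumption. So we may suppose that
$$d_{X\cup Z}(x)\ge10K_0Ks,\qquad |x-q(u_0)|<Ks$$
for some $u_0\in\Omega$. By \eqref{distances}, $d_{Z_0}(u_0)\ge9Ks$. Thus the ball $\Delta=B(u_0,5Ks)$ is contained in $\Omega$ and $d_{Z_0}\ge s$ on it. In particular, \eqref{tangential} gives
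\begin{equation}\label{curvature}
|D^2\psi|\le C/s\quad\text{on }\Delta.
\end{equation}
For $y\in B(x,s)$ we have $d_{X\cup\overline\Gamma}(y)=\dist(y,\Gamma)<2Ks$. Every point of $\overline\Gamma$ nearest to $y$ is within $4Ks$ of $q(u_0)$, hence belongs to $q(\Delta)$.

\emph{Step 2: a field along the sheet.} For $u\in\Delta$, let $w(u)$ consist of the first $j$ coordinates of $v+\lambda L(s)(q(u)-x)$, and put $\bar v(u)=Dq(u)w(u)$. By Corollary \ref{two}, there is an $\F_1$--admissible vector at $q(u)$ of the form $v+\lambda L(s)(q(u)-x)+O(s)$. It is tangent to $\Gamma$, so it equals $Dq(u)w'$ with $w'=w(u)+O(s)$. By \eqref{tangential}, adding a tangent vector of size $O(s)$ preserves admissibility. Hence $\bar v(u)$ is $\F_1$--admissible and
\begin{equation}\label{vbar}
\bar v(u)=v+\lambda L(s)(q(u)-x)+O(s).
\end{equation}
The first derivatives of $\psi$ are bounded functions of $\F_1$, so \eqref{adm} gives $D^2\psi(u)(w(u),\cdot)=O(1)$. Since $Dw=\lambda L(s)I$, we get $D\bar v=\lambda L(s)Dq+O(1)$. Therefore
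\begin{equation}\label{lipschitz}
\bar v-\lambda L(s)\,q\quad\text{is $C$--Lipschitz on }\Delta.
\end{equation}

\emph{Step 3: local extensions.} On $B(x,s)$ define
$$\rho(y)=\max\{\tau,\ \gamma\dist(y,\Gamma)/10\}.$$
This function is $1/10$--Lipschitz and $\tau\le\rho\le s$. Choose a maximal, necessarily finite, set of points $y\in B(x,s)$ such that the balls $B(y,\rho(y)/10)$ are disjoint. The balls $B(y,\rho(y)/2)$ cover $B(x,s)$. The balls $B_y=B(y,\rho(y))$ have bounded overlap, and two of them that meet have comparable radii. Thus there is a smooth partition of unity $(\beta_y)$ on $B(x,s)$, subordinate to the $B_y$, with $|\nabla\beta_y|\le C/\rho(y)$.

Fix one of these points $y$. Write $\rho=\rho(y)$, and let $q=q(u)$ be a nearest point of the sheet, so that $|y-q|\le C\rho$. Let $e_1,\dots,e_j$ be an orthonormal basis of $T_q\Gamma$ and let $\Pi$ be the orthogonal projection onto this space. We move $\bar v(u)$ from $q$ to $y$ by Corollary \ref{two} at the scale $\rho$, and extend the resulting vector to $B_y$ by the goodness of $X\cup\overline\Gamma$. We obtain a field
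$$W^0(z)=\bar v(u)+\lambda L(\rho)(z-q)+O(\rho)$$
that satisfies \eqref{Wc}, and \eqref{Wb} with $\rho$ in place of $s$.

These fields cannot yet be glued, because they expand the directions tangent to $\Gamma$ faster than $\bar v$ does. To correct this, note that by \eqref{tangential} the vectors $se_i$ are $\F_1$--admissible at $q$ for the value zero of the parameter. Move and extend them in the same way, with that value, and divide by $s$. This gives fields $E_i$ on $B_y$ with
$$E_i=e_i+O(\rho/s),\qquad DE_i=O(1/s),\qquad |dg\,E_i|\le C\left(|g|+\sqrt\tau\right)/s.$$
Let $\omega=\lambda(L(\rho)-L(s))=\lambda\log(s/\rho)$. Then $0\le\omega\le\lambda L(\tau)$ and $\omega\rho\le s$. Therefore the field
$$J(z)=\omega\sum_{i=1}^j\langle z-q,e_i\rangle E_i(z)$$
satisfies
$$J=\omega\,\Pi(z-q)+O(\rho),\qquad DJ=\omega\,\Pi+O(1),\qquad |dg\,J|\le C\left(|g|+\sqrt\tau\right).$$
Put $W_y=W^0-J$. Because $\lambda L(\rho)-\omega=\lambda L(s)$, this field satisfies \eqref{Wb} and \eqref{Wc} on $B_y$. Moreover,
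\begin{equation}\label{model}
W_y(z)=\bigl[\bar v(u)-\lambda L(s)q\bigr]+\lambda L(s)z+\omega(I-\Pi)(z-q)+O(\rho).
\end{equation}
By \eqref{vbar} and $\omega\rho\le s$, it also satisfies \eqref{Wa}.

\emph{Step 4: gluing.} Suppose that $B_y$ meets $B_{y'}$, and denote with primes the objects attached to $y'$. Then $q-q'=O(\rho)$ and $\omega-\omega'=O(1)$. By \eqref{lipschitz}, the two brackets in \eqref{model} differ by $O(\rho)$. By \eqref{curvature},
$$\Pi-\Pi'=O(\rho/s),\qquad (I-\Pi)(q'-q)=O(\rho^2/s).$$
Using $\omega\rho\le s$ once more, we get $W_y-W_{y'}=O(\rho)$ on the intersection. Define $W=\sum\beta_yW_y$. Since $\sum\nabla\beta_y=0$, it follows that
$$DW=\sum\beta_y\,DW_y+O(1).$$
Hence $W$ satisfies \eqref{Wb}. Conditions \eqref{Wa} and \eqref{Wc} are preserved by convex combinations, so $W$ is an extension of $v$.
\end{proof}

\begin{cor}\label{empty}
The empty set is good.
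\end{cor}
\begin{proof}
A closed subanalytic set of dimension $j\ge0$ is the union of the closures of finitely many sheets of dimension $j$ and a closed subanalytic set of smaller dimension. Indeed, divide its regular part of dimension $j$ according to which Pl\"ucker coordinate of the tangent space is largest in modulus, and take a cell decomposition of each part with the corresponding $j$ coordinates first. The cells of dimension $j$ are then sheets.

If the set is good, we remove these sheets one at a time by Lemma \ref{remove} and obtain a good set of smaller dimension. Starting from Lemma \ref{base}, we reach the empty set in finitely many steps.
\end{proof}

\begin{cor}\label{fields}
Let $f$ be a $C^2$ semialgebraic function on $\R^n$, let $\alpha\ge2$ be rational and write $r=|x|$. The following fields exist and are smooth on a punctured neighborhood of the origin, with estimates as $r\to0$.
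\begin{enumerate}
\item[(i)] A field $V$ such that
$$V=x+o(r),\qquad DV=O(1),\qquad\langle DV\xi,\xi\rangle\ge(1-o(1))|\xi|^2,$$
and $\langle V,\nabla f\rangle=\alpha f+o(r^\alpha)$ uniformly on every set on which $f/r^\alpha$ is bounded.
\item[(ii)] For all but finitely many $c\in\R$, a field $Y$ such that, with $g_c=f-cr^\alpha$,
$$Y=O(r),\qquad DY=O(1),\qquad\langle Y,\nabla g_c\rangle=r^\alpha+O(|g_c|)+o(r^\alpha).$$
\end{enumerate}
\end{cor}
\begin{proof}
For large $i$ let $s_i=2^{-i}$ and $\tau_i=s_i^{2\alpha+2}$. Take a smooth partition of unity $(\beta_i)$ on a punctured neighborhood of the origin, with $\beta_i$ supported in $s_i/4<r<s_i$ and $|\nabla\beta_i|\le C/s_i$.

(i) Apply Corollary \ref{empty} with $g=f$ and $\lambda=1$. The zero vector at the origin is admissible with some constant. Let $W_i$ be an extension of it for $s_i$ and $\tau_i$, and put $V=\sum\beta_iW_i/L(s_i)$. By \eqref{Wa}, $W_i/L(s_i)=x+o(r)$ on the support of $\beta_i$. Hence
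$$V=x+o(r),\qquad DV=\sum\beta_i\,DW_i/L(s_i)+o(1),$$
and \eqref{Wb} gives the estimates on $DV$. Where $f/r^\alpha$ is bounded, we have on the same support
$$\varphi(f)=\alpha L(r)f+r^\alpha\varphi(f/r^\alpha)=\alpha L(s_i)f+O(r^\alpha),$$
and \eqref{Wc} gives the last assertion.

(ii) Apply Corollary \ref{empty} on $\R^{n+1}$ with $g(x,c)=f(x)-c|x|^\alpha$ and $\lambda=0$. For all but finitely many $c$, a segment of the line $\{0\}\times\R$ around $(0,c)$ lies in a single piece, and each function of that piece either vanishes on the segment or is nonzero at $(0,c)$. For such $c$, the vector $(0,1)$ is admissible at $(0,c)$. Its extensions for $s_i$ and $\tau_i$, restricted to $\R^n\times\{c\}$, have the form $(Y_i,1+O(s_i))$, with $Y_i=O(s_i)$, $DY_i=O(1)$ and
$$\langle Y_i,\nabla g_c\rangle-(1+O(s_i))\,r^\alpha=O\left(|g_c|+s_i^{\alpha+1}\right).$$
The field $Y=\sum\beta_iY_i$ has the required properties.
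\end{proof}

\section{Proof of the instability}

Let $P$ be as in Theorem \ref{B}; the exponent $\alpha$ is rational and at least two. Write
$$f=-P,\qquad r=|x|,\qquad e=x/r,\qquad\nu=\alpha/2,\qquad F=f/r^\alpha.$$
By \eqref{depth}, $F\le M+o(1)$. In terms of the momentum $p=a(x)\dot x$, equation \eqref{forced} gives
\begin{equation}\label{momentum}
\dot x=p+O(r|p|),\qquad\dot p=\nabla f+Q+O(|p|^2).
\end{equation}
We regard the energy $H=T+P$ and the normalized radial speed $G=\dot r/r^\nu$ as functions of $(x,p)$. Note that $\dot H=\langle Q,\dot x\rangle$.

Call $c\in(0,M)$ \emph{regular} if the field $Y$ of Corollary \ref{fields} exists. Fix a regular $c$, put $\sigma=\sqrt{2c}$ and consider the region
$$\E=\left\{(x,p):\ 0<r\le r_0,\ |H|\le\varepsilon^2r^\alpha\right\}.$$

\begin{lema}\label{chetaev}
There are $C_0,\varepsilon_0>0$, depending only on $P$ and $c$, with the following property. If $0<\varepsilon<\varepsilon_0$ and $\Vert Q\Vert\le\varepsilon^3$, then for every small enough $r_0$ there is a smooth function $\chi(x,p)$ such that, on $\E$ and at all times,
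\begin{equation}\label{chi}
|\chi-(G-\sigma)|\le C_0\,\varepsilon,\qquad r^{1-\nu}\dot\chi\ge\varepsilon/2-C_0\,(G-\sigma)^2.
\end{equation}
\end{lema}
\begin{proof}
In this proof the constants depend only on $P$ and $c$, and $o(1)$ denotes terms that tend to zero with $r$, uniformly on $\E$ and in time. Let $\varepsilon^2<M/2$. On $\E$ we have $T=f+H$, so for small $r_0$ the function $F$ is bounded and $|\dot x|\le2\sqrt M\,r^\nu$. Hence
\begin{equation}\label{force}
|\dot p-\nabla f|\le(\varepsilon^3+o(1))\,r^{\alpha-1}.
\end{equation}
Write $p=r^\nu(\sigma e+u)$ and $u_e=\langle u,e\rangle$. The vector $u$ is bounded and
\begin{equation}\label{energy}
2F=|\sigma e+u|^2+O(\varepsilon^2)+o(1),\qquad G=\sigma+u_e+o(1).
\end{equation}
Let $p_c(x)=\sigma r^\nu e$, so that $p-p_c=r^\nu u$. With the fields of Corollary \ref{fields}, define
$$\chi=r^{-1-\nu}\bigl(\langle V,p\rangle+\varepsilon\langle Y,p-p_c\rangle\bigr)-\sigma.$$
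Then $\chi=u_e+O(\varepsilon|u|)+o(1)$, which gives the first inequality.

By Corollary \ref{fields}(i), \eqref{momentum}, \eqref{force} and \eqref{energy},
\begin{align*}
r^{-\alpha}\frac d{dt}\langle V,p\rangle&=r^{-\alpha}\bigl(\langle DV\dot x,p\rangle+\langle V,\dot p\rangle\bigr)\\
&\ge|\sigma e+u|^2+\alpha F-\varepsilon^3-o(1)\\
&\ge(1+\nu)|\sigma e+u|^2-C\varepsilon^2-o(1).
\end{align*}
Next, $Dp_c=O(r^{\nu-1})$ and $(Dp_c)\,p_c=\nabla(cr^\alpha)$. Since $\dot x=p_c+r^\nu(u+o(1))$,
$$\frac d{dt}(p-p_c)=\nabla g_c+r^{\alpha-1}\bigl(O(|u|+\varepsilon^3)+o(1)\bigr).$$
By \eqref{energy}, $g_c/r^\alpha=F-c=O(|u|+\varepsilon^2)+o(1)$. Also $\langle DY\dot x,p-p_c\rangle=O(r^\alpha|u|)$. Thus Corollary \ref{fields}(ii) gives
$$r^{-\alpha}\frac d{dt}\langle Y,p-p_c\rangle\ge1-C|u|-C\varepsilon^2-o(1).$$
Finally, the derivative of the factor $r^{-1-\nu}$ contributes to $r^{1-\nu}\dot\chi$ the term
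$$-(1+\nu)\,G\,(\chi+\sigma)=-(1+\nu)(\sigma+u_e)^2+O(\varepsilon|u|)+o(1).$$
Adding the three contributions,
$$r^{1-\nu}\dot\chi\ge\varepsilon+(1+\nu)\left(|u|^2-u_e^2\right)-C\varepsilon|u|-C\varepsilon^2-o(1).$$
Now $|u|^2-C\varepsilon|u|\ge-C^2\varepsilon^2/4$ and $u_e^2=(G-\sigma)^2+o(1)$. The second inequality follows by taking first $\varepsilon$ and then $r_0$ small.
\end{proof}

\begin{cor}\label{trap}
Decreasing $\varepsilon_0$ and then $r_0$ if necessary, we have $\sigma-C_0\varepsilon\ge\sigma/2$, the set $\N=\E\cap\{\chi\ge0\}$ satisfies
$$\E\cap\{G\ge\sigma+C_0\varepsilon\}\subset\N\subset\{G\ge\sigma-C_0\varepsilon\},$$
and every motion that is in $\N$ at some time remains there until it reaches $r=r_0$, which happens in finite time.
\end{cor}
\begin{proof}
The inclusions follow from \eqref{chi}. Where $\chi=0$ we have $r^{1-\nu}\dot\chi\ge\varepsilon/2-C_0^3\varepsilon^2>0$. On $\N$ we have $\dot r\ge\sigma r^\nu/2$, hence
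$$|\dot H|\le2\sqrt M\,(\varepsilon^3+o(1))\,r^{\alpha-1+\nu}<\frac d{dt}\left(\varepsilon^2r^\alpha\right).$$
So each of the functions $\chi$ and $\varepsilon^2r^\alpha\pm H$ has positive derivative at the points of $\N$ where it vanishes. A motion can therefore leave $\N$ only through $r=r_0$. Because $\dot r\ge\sigma r^\nu/2$ and $p$ is bounded, it gets there in finite time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Fix a regular $c$ and $\varepsilon<\varepsilon_0$ with $\sigma+C_0\varepsilon<\sqrt{2M}$, and let $\eta=\varepsilon^3$. For small $\delta>0$, let $z_\delta=(x,p)$ be a state in which $x$ maximizes $f$ on the sphere $r=\delta$, and $p$ is the positive multiple of $x$ with $H=0$. As $\delta\to0$,
$$z_\delta\to(0,0),\qquad G(z_\delta)\to\sqrt{2M}.$$
Hence $z_\delta\in\N$ for small $\delta$, and the motion that starts at $z_\delta$ at any time reaches $r=r_0$. This proves the instability.

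For fixed $\delta$, the duration of this trip is a bounded function of the starting time. It is also continuous, because the sphere $r=r_0$ is crossed transversally. So we can choose the starting time in such a way that the arrival time is zero. We may assume $r_0\le1$, and then $\dot r\le2\sqrt M\,r$ on $\N$. Hence $r(t)\ge r_0\exp(2\sqrt M\,t)$ along these motions, and their starting times tend to $-\infty$ as $\delta\to0$. By the Arzel\`a--Ascoli Theorem, a sequence of them converges, uniformly on compact subsets of $(-\infty,0]$, to a motion contained in $\N$. It is asymptotic because $\dot r\ge\sigma r^\nu/2$ and $|\dot x|\le2\sqrt M\,r^\nu$.

Suppose now that $\Vert Q\Vert=0$. Then Corollary \ref{trap} applies to every regular $c'$ and every small $\varepsilon'$, giving a constant $C_0'$ independent of $\varepsilon'$, a radius $r_0'\le r_0$ and a set $\N'$. For small $\delta$ the state $z_\delta$ also lies in $\N'$. Thus the limit motion lies in $\N'$ while $r<r_0'$, and as $t\to-\infty$,
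$$\sqrt{2c'}-C_0'\varepsilon'\le\liminf G\le\limsup G\le\sqrt{2(M+\varepsilon'^2)}.$$
Letting first $\varepsilon'\to0$ and then $c'\to M$, we obtain \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Equation \eqref{EL} is equation \eqref{forced} with $Q=\nabla P-\nabla U$. Since $\alpha\le k$, the Hypothesis gives $\Vert Q\Vert=0$, and Theorem \ref{B} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{jets}]
If $\mu>0$, all these potentials have a strict minimum. If $\mu<0$, Theorem \ref{A} applies. If $\mu=0$, the semialgebraic function $\min_{|x|=r}P$ is $O(r^{k+2\kappa})$ for some rational $\kappa>0$. The two potentials $P\pm|x|^{k+\kappa}$ are semialgebraic, of class $C^k$, and have $k$--jet $P$. The first has a strict minimum, and the second is unstable by Theorem \ref{B} with $Q=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flat}]
By Theorem \ref{A}, $\liminf U(x)/|x|^k\ge0$ for every $k\ge2$. Hence $h(r)=\max_{|x|\le r}(-U)\ge0$ is $o(r^k)$ for every $k$. Let $\beta\ge0$ be a smooth function supported in $1/2<|x|<4$ and equal to one on $1\le|x|\le2$. The function
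$$U_0(x)=\sum_{i\ge i_0}\left(h(2^{1-i})+\exp(-2^i)\right)\beta(2^ix),$$
with $i_0$ large, is smooth and flat, and $U_0>-U$ on a punctured neighborhood of the origin.
\end{proof}

\section{Proof of the cohomology formula}

We return to equation \eqref{EL} under the Hypothesis, so that $\Vert Q\Vert=0$. An asymptotic motion lies in the level $T+U=0$, and by uniqueness it never passes through $x=0$. On this level $H=P-U=o(r^\alpha)$. Thus, given $\varepsilon$, its part $0<r\le r_0$ is contained in $\E$ for small $r_0$, and
\begin{equation}\label{GF}
G^2\le2F+o(1)\le2M+o(1).
\end{equation}
Let $\Sigma$ be the finite set consisting of $M$ and the values in $(0,M)$ that are not regular.

\begin{lema}\label{limit}
If an asymptotic motion satisfies $\limsup_{t\to-\infty}G>0$, then $G\to\sqrt{2c_*}$ for some $c_*$ in $\Sigma$.
\end{lema}
\begin{proof}
Let $c$ be regular with $\sigma<\limsup G$. For small $\varepsilon$, the motion is in $\N$ at arbitrarily early times, and then at all sufficiently early times by Corollary \ref{trap}. Hence $\liminf G\ge\sigma-C_0\varepsilon$. Since $\varepsilon$ and $c$ are arbitrary, and in view of \eqref{GF}, $G$ has a limit $\sqrt{2c_*}$ with $0<c_*\le M$.

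Suppose that $c_*$ is regular and apply Lemma \ref{chetaev} with $c=c_*$. At early times $\chi$ is bounded and
$$\dot\chi\ge\frac\varepsilon4\,r^{\nu-1}\ge\frac{\varepsilon}{8\sqrt M}\,\frac d{dt}\log r.$$
This is impossible, because $\log r\to-\infty$ as $t\to-\infty$.
\end{proof}

\begin{lema}\label{hardt}
For all but finitely many $c$ there is $\kappa_0>0$ with the following property. If $0<\kappa<\kappa_0$, $r_0$ is small and $0<\delta\le r_0$, then the set $\Lambda_\delta=\{r=\delta,\ F\ge c+\kappa\}$ is a deformation retract of both
$$\{r=\delta,\ F\ge c\}\qquad\text{and}\qquad D=\{0<r\le r_0,\ F\ge c-\kappa\}.$$
\end{lema}
\begin{proof}
By Hardt's Theorem \cite{Ha}, a continuous semialgebraic map is a trivial fibration over each member of some finite semialgebraic partition of its target. Apply it to the map $(r,F)$ on $\R^n\setminus\{0\}$. The boundaries of the members in the half plane $r>0$ accumulate at only finitely many points of the line $r=0$. For every other point $(0,c)$, the map is trivial over a rectangle $(0,r_1]\times[c-\kappa_0,c+\kappa_0]$. Raising $F$ in this trivialization retracts $\{F\ge c-\kappa\}$ and $\{F\ge c\}$ onto $\{F\ge c+\kappa\}$, keeping $r\le r_1$ fixed. By the same theorem, the map $r$ on the last set is trivial over $(0,r_0]$ for small $r_0$.
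\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $c\notin\Sigma$ be as in Lemma \ref{hardt}. Take $\kappa<\kappa_0$ such that $[c-3\kappa,c+3\kappa]$ is contained in $(0,M)\setminus\Sigma$. Choose $\varepsilon$ so small that
$$\sqrt{2(c-\kappa)}<\sigma-C_0\varepsilon,\qquad\sigma+C_0\varepsilon<\sqrt{2(c+\kappa)},$$
and then choose $r_0$ small. Let $N$ be the intersection of $\N$ with the level $T+U=0$, and let $N_\delta=N\cap\{r=\delta\}$, a compact set. By \eqref{GF}, the projection $\pi(x,p)=x$ maps $N$ into $D$.

By Corollary \ref{trap}, the flow maps $N_\delta$ homeomorphically onto a compact subset of $N_{r_0}$. These subsets decrease as $\delta\to0$, and their intersection consists of the states whose whole past lies in $N$. We claim that the intersection is $\A_c$. Indeed, by Lemma \ref{limit} and the choice of $\kappa$, each of the two conditions implies that the trajectory is asymptotic with $\lim G>\sqrt{2(c+3\kappa)}$. Conversely, such a trajectory belongs to $\A_c$ and, by Corollary \ref{trap}, lies in $N$ until it reaches $r=r_0$. Hence $\A_c$ is compact, and by the continuity of \v Cech cohomology,
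\begin{equation}\label{cech}
\check H^*(\A_c)=\varinjlim_{\delta\to0}\check H^*(N_\delta).
\end{equation}
The maps into the limit are induced by the maps $j_\delta:\A_c\to N_\delta$ given by the backward flow. The flow also shows that $\pi\circ j_\delta$ is homotopic to $\pi$ in $D$, and that the projections $N_\delta\to D$ are compatible up to homotopy. We prove that $\pi^*:H^*(D)\to\check H^*(\A_c)$ is an isomorphism.

For $x\in\Lambda_\delta$, let $i_\delta(x)=(x,p)$, where $p$ is the positive multiple of $x$ with $T+U=0$. At this state $G=\sqrt{2F}+o(1)$, so $i_\delta$ maps $\Lambda_\delta$ into $N_\delta$ for small $\delta$. The composition $\pi\circ i_\delta$ is the inclusion of $\Lambda_\delta$ in $D$, a homotopy equivalence. Hence $H^*(D)\to\check H^*(N_\delta)$ is injective for every small $\delta$, and $\pi^*$ is injective by \eqref{cech}.

Now apply Corollary \ref{trap} to the regular value $c+2\kappa$, with a smaller $\varepsilon$. It shows that all the trajectories of $\A_c$ satisfy $G\ge\sqrt{2c+3\kappa}$ below a common radius. By \eqref{GF}, $\pi\circ j_\delta$ maps $\A_c$ into $\Lambda_\delta$ for small $\delta$. Join the momenta of $j_\delta$ and of $i_\delta\circ\pi\circ j_\delta$ by a segment, and project it radially onto the ellipsoid $T=-U(x)$. The function $G$ is linear in $p$ and exceeds $\sigma+C_0\varepsilon$ at both ends, and the projection multiplies $p$ by a factor at least one. So we obtain a homotopy between the two maps within $N_\delta$.

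By \eqref{cech}, every class in $\check H^*(\A_c)$ has the form $j_\delta^*\zeta$ with $\delta$ as small as we wish. The homotopy gives $j_\delta^*\zeta=(\pi\circ j_\delta)^*\,i_\delta^*\zeta$. The class $i_\delta^*\zeta$ extends from $\Lambda_\delta$ to $D$, hence $j_\delta^*\zeta$ is in the image of $\pi^*$. Thus $\pi^*$ is an isomorphism, and Lemma \ref{hardt} gives the formula.
\end{proof}

\begin{thebibliography}{BMP}

\bibitem[AG]{AG}
Alva G J M, Garcia M V P 2015 \emph{A partial reciprocal of Dirichlet Lagrange Theorem detected by jets}, arXiv:1508.07427.

\bibitem[Ar]{Ar}
Arnold V I 2004 \emph{Arnold's Problems}, Springer-Verlag.

\bibitem[Ba]{Ba}
Barone-Netto A 1984 \emph{Jet-detectable extrema}, Proc. Amer. Math. Soc. {\bf 92} 604--8.

\bibitem[BB]{BB}
Bertotti M L, Bolotin S V 2000 \emph{On the influence of the kinetic energy on the stability of equilibria of natural Lagrangian systems}, Arch. Ration. Mech. Anal. {\bf 152} 65--79.

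\bibitem[BJK]{BJK}
Beretti T, Jentzen A, Kuckuck B 2026 \emph{Resolution of the converse Lagrange--Dirichlet conjecture: Stability classification for locally definable potentials}, arXiv:2612.37970.

\bibitem[BMP]{BMP}
Burgos J M, Maderna E, Paternain M 2021 \emph{On the Lyapunov instability in Newtonian dynamics}, Nonlinearity {\bf 34}; arXiv:1906.11962.

\bibitem[BN]{BN}
Bolotin S V, Negrini P 1995 \emph{Asymptotic solutions of Lagrangian systems with gyroscopic forces}, NoDEA {\bf 2} 417--44.

\bibitem[Bu1]{Bu1}
Burgos J M 2021 \emph{A proof of the Palamodov's total instability conjecture}, arXiv:2108.05829.

\bibitem[Bu2]{Bu2}
------- 2025 \emph{McGehee blowup for Lagrangian systems and instability of equilibria}, arXiv:2506.19135.

\bibitem[CM]{CM}
Cluckers R, Miller D J 2013 \emph{Lebesgue classes and preparation of real constructible functions}, J. Funct. Anal. {\bf 264}; arXiv:1209.3439.

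\bibitem[Di]{Di}
Dirichlet P G L 1846 \emph{\"Uber die Stabilit\"at des Gleichgewichts}, J. Reine Angew. Math. {\bf 32} 85--8.

\bibitem[DM]{DM}
van den Dries L, Miller C 1996 \emph{Geometric categories and o-minimal structures}, Duke Math. J. {\bf 84} 497--540.

\bibitem[FGT]{FGT}
Freire R S, Garcia M V P, Tal F A 2008 \emph{Instability of equilibrium points of some Lagrangian systems}, J. Differential Equations {\bf 245} 490--504.

\bibitem[Gr]{Gr}
Graf G M 1990 \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. {\bf 132} 73--101.

\bibitem[GT]{GT}
Garcia M V P, Tal F A 2003 \emph{Stability of equilibrium of conservative systems with two degrees of freedom}, J. Differential Equations {\bf 194} 364--81.

\bibitem[Ha]{Ha}
Hardt R M 1980 \emph{Semi-algebraic local-triviality in semi-algebraic mappings}, Amer. J. Math. {\bf 102} 291--302.

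\bibitem[Ko]{Ko}
Kozlov V V 1987 \emph{Asymptotic motions and the inversion of the Lagrange-Dirichlet theorem}, J. Appl. Math. Mech. {\bf 50} 719--25.

\bibitem[KP]{KP}
Kozlov V V, Palamodov V P 1982 \emph{On asymptotic solutions of the equations of classical mechanics}, Soviet Math. Dokl. {\bf 25} 335--9.

\bibitem[La]{La}
Laloy M 1976 \emph{On equilibrium instability for conservative and partially dissipative systems}, Internat. J. Non-Linear Mech. {\bf 11} 295--301.

\bibitem[Lag]{Lag}
Lagrange J L 1788 \emph{M\'ecanique analytique}, Veuve Desaint, Paris.

\bibitem[LR]{LR}
Lion J-M, Rolin J-P 1997 \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier {\bf 47} 859--84.

\bibitem[Ly]{Ly}
Lyapunov A M 1892 \emph{General problem of the stability of motion}, Kharkov; French transl., Ann. of Math. Studies {\bf 17}, Princeton Univ. Press, 1947.

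\bibitem[Mc]{Mc}
McGehee R 1974 \emph{Triple collision in the collinear three-body problem}, Invent. Math. {\bf 27} 191--227.

\bibitem[MN]{MN}
Moauro V, Negrini P 1989 \emph{On the inversion of Lagrange-Dirichlet theorem}, Differential Integral Equations {\bf 2} 471--8.

\bibitem[Mo]{Mo}
Mostowski T 1985 \emph{Lipschitz equisingularity}, Dissertationes Math. {\bf 243}.

\bibitem[NS]{NS}
Nowel A, Szafraniec Z 2002 \emph{On trajectories of analytic gradient vector fields}, J. Differential Equations {\bf 184} 215--23.

\bibitem[Pa1]{Pa1}
Palamodov V P 1977 \emph{Stability of equilibrium in a potential field}, Funktsional. Anal. i Prilozhen. {\bf 11} (4) 42--55.

\bibitem[Pa2]{Pa2}
------- 1995 \emph{Stability of motion and algebraic geometry}, Amer. Math. Soc. Transl. Ser. 2 {\bf 168} 5--20.

\bibitem[Par]{Par}
Parusi\'nski A 1994 \emph{Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ecole Norm. Sup. {\bf 27} 661--96.

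\bibitem[Ta]{Ta}
Taliaferro S D 1990 \emph{Instability of an equilibrium in a potential field}, Arch. Rational Mech. Anal. {\bf 109} 183--94.

\bibitem[Yu]{Yu}
Yuan X 2026 \emph{Zero-energy asymptotic motions and Arnold's instability problem}, arXiv:2611.19880.

\end{thebibliography}

\end{document}
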